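\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\PSH}{{\rm PSH}}
\newcommand{\vol}{{\rm Vol}}
\newcommand{\capa}{{\rm Cap}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\e}{\varepsilon}
\newcommand{\mean}[1]{\langle #1\rangle}

\title[The sharp Dini condition for subsolutions]{The sharp Dini condition in the subsolution theorem for complex Monge-Amp\`ere equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the moduli of continuity $\varpi$ for which a $\varpi$-continuous subsolution to a complex Monge-Amp\`ere equation forces the solution to be continuous. In every dimension $n\geq 2$, in strictly pseudoconvex domains and on compact K\"ahler manifolds, this happens if and only if $\int_0 \frac{\varpi(t)}{t|\log t|}dt<\infty$. The sufficient condition of Ko{\l}odziej-Nguyen and Charabati-Zeriahi has $\varpi^{1/n}$ in place of $\varpi$. The proof of sufficiency also applies to Hermitian manifolds and to Hessian equations.
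\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A complex Monge-Amp\`ere equation with a singular right-hand side is often solved by exhibiting a subsolution. One then wants to know how much of the regularity of the subsolution passes to the solution.

Let $\Omega\subset\C^n$ be a smoothly bounded strictly pseudoconvex domain, $\mu$ a positive Borel measure on $\Omega$, and $g\in C(\partial\Omega)$. Consider the Dirichlet problem
\begin{equation}\label{eq: Dir}
u\in\PSH(\Omega)\cap L^\infty(\Omega),\qquad (dd^cu)^n=\mu,\qquad u=g \ \text{ on }\partial\Omega,
\end{equation}
and assume that there is a continuous subsolution:
\begin{equation}\label{eq: sub}
\varphi\in\PSH(\Omega)\cap C(\overline\Omega),\qquad \mu\leq (dd^c\varphi)^n,\qquad \varphi=0\ \text{ on }\partial\Omega.
\end{equation}
By a theorem of Ko{\l}odziej \cite{Kol95}, \eqref{eq: Dir} has a unique solution. His continuous subsolution problem \cite[Question 14]{DGZ16} asks about the continuity of this solution. When $n=1$ it is always continuous.

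For $n\geq2$ the positive results depend on the modulus of continuity $\kappa_\varphi$ of $\varphi$. Nguyen \cite{Ng20} treated H\"older continuous subsolutions. Ko{\l}odziej and Nguyen \cite{KN20} proved continuity for compactly supported $\mu$ when
\begin{equation}\label{eq: KN}
\int_0^{1/2}\frac{\kappa_\varphi(t)^{1/n}}{t|\log t|}\,dt<+\infty,
\end{equation}
and Charabati and Zeriahi \cite[Theorem 4]{CZ20} removed the restriction on the support. To our knowledge, \eqref{eq: KN} is the weakest condition on $\kappa_\varphi$ known to be sufficient, and the optimal condition had not been identified. See \cite{Pre26} for other recent work on continuous solvability.

\medskip
Our main result identifies the optimal condition. By a \emph{modulus} we mean a continuous, concave, nondecreasing function $\varpi:[0,\infty)\to[0,\infty)$ vanishing exactly at $0$.

\begin{theorem}\label{thm: main}
Let $n\geq 2$ and let $\varpi$ be a modulus. The solution to \eqref{eq: Dir} is continuous for all $g,\mu,\varphi$ satisfying \eqref{eq: sub} and $\kappa_\varphi\leq\varpi$ if and only if
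\begin{equation}\label{eq: Dini}
\int_0^{1/2}\frac{\varpi(t)}{t|\log t|}\,dt<+\infty.
\end{equation}
If \eqref{eq: Dini} fails, there is a discontinuous solution with $g=0$ and $\mu$ compactly supported.
\end{theorem}

The threshold does not depend on the dimension. For $\varpi(t)=(\log\log\frac1t)^{-a}$ it is $a>1$, whereas \eqref{eq: KN} requires $a>n$. Continuity of $\varphi$ alone is thus not enough. The necessity statement is much more precise than that, since it covers every modulus for which the integral diverges, however slowly.

The same threshold appears on a compact manifold $X$. We say that a positive measure $\mu$ on $X$ is \emph{$\varpi$-dominated} if each point has a coordinate neighborhood on which $\mu\leq(dd^c\varphi)^n$ for some psh function $\varphi$ with $\kappa_\varphi=O(\varpi)$.

\begin{theorem}\label{thm: compact}
Let $(X,\omega)$ be a compact Hermitian manifold of dimension $n\geq2$ and let $\varpi$ be a modulus.
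\begin{enumerate}
\item If \eqref{eq: Dini} holds and $\mu$ is $\varpi$-dominated, then every bounded $\omega$-psh function $u$ with $(\omega+dd^cu)^n\leq\mu$ is continuous.
\item If $\omega$ is K\"ahler, the equation $(\omega+dd^cu)^n=\mu$ has a continuous $\omega$-psh solution for every $\varpi$-dominated $\mu$ of mass $\int_X\omega^n$ if and only if \eqref{eq: Dini} holds.
\end{enumerate}
\end{theorem}

The H\"older case of the existence statement is \cite[Theorem 4.3]{DDGKPZ14}. Our argument also improves the subsolution theorem for complex $m$-Hessian equations, $m<n$. We replace the condition $\int_0\kappa_\varphi(t)^{1/m}\,dt/t<\infty$ of \cite[Theorem 3]{CZ20} by $\int_0\kappa_\varphi(t)\,dt/t<\infty$, see Theorem \ref{thm: Hessian}. We do not know whether this last condition is optimal.

\medskip
The proof of sufficiency is built on the perturbation argument of Lu, Phung and T\^o \cite{LPT21}, which goes back to \cite{Kol96,GLZ18}. One isolates the set where $u$ lies far below its regularization, and compensates the mass of this set by a small multiple of an auxiliary potential. We must show that such a potential exists for our measures. For this we perturb a second time, inside Ko{\l}odziej's capacity iteration \cite{Kol98}: sublevel sets are measured relative to $\e\varphi$ rather than to a constant. As in \cite{KN20,CZ20}, $\varphi$ is compared with its convolutions. Each step of the iteration now costs $\e^{1-n}\varpi$ instead of $\varpi^{1/n}$, and the error $\e$ is incurred only once.

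For necessity we perturb a smooth function near a long, heavily folded holomorphic disc. On each of many disjoint annuli of the disc, and at a different distance from it each time, we replace the potential by its harmonic extension. These perturbations do not add up, because the annuli are disjoint. Their effects on a subsolution do add up, by the comparison principle. One disc accounts for a range $N\leq \log\log\frac1t\leq CN$ in \eqref{eq: Dini}. To add up many such ranges we nest the discs, and a self-similar covering map keeps their degrees under control.

Several classical devices enter this construction. The covering is of the type used by Ahlfors and Grunsky \cite{AG37}. Self-maps of the disc with small hyperbolic derivative are studied in \cite{AAN99}; ours come from Schur's algorithm. Attaching discs along a circle by a high power of the variable is familiar from Poletsky's theory \cite{Pol91}, and nested tubes around curves appear in Wermer's example \cite{Wer82}.

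\medskip
\noindent{\bf Organization of the paper.} Section \ref{sect: back} lists the facts we use from pluripotential theory. Sufficiency is proved in Section \ref{sect: suff} and necessity in Section \ref{sect: nec}.

\section{Backgrounds}\label{sect: back}

We use the Monge-Amp\`ere operator and the capacity of Bedford and Taylor \cite{BT82}; see \cite{GZ17} for the standard facts below. We write $\kappa_f(r)=\sup\{|f(x)-f(x')| : |x-x'|\leq r\}$.

\begin{lemma}[Comparison principle]\label{lem: CP}
Let $u,v,u_1,\dots,u_{n-1}$ be bounded psh functions on a bounded domain $U\subset\C^n$, with $\liminf_{z\to\partial U}(u-v)\geq0$. Set $T=dd^cu_1\wedge\dots\wedge dd^cu_{n-1}$.
\begin{enumerate}
\item[(a)] $\int_{\{u<v\}}dd^cv\wedge T\leq\int_{\{u<v\}}dd^cu\wedge T$.
\item[(b)] If $(dd^cu)^n\leq(dd^cv)^n$ on $\{u<v\}$, then $u\geq v$.
\item[(c)] $s^n\capa(\{u<v-s\},U)\leq\int_{\{u<v\}}(dd^cu)^n$ for all $s>0$.
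\end{enumerate}
\end{lemma}

We also use Demailly's inequality
\begin{equation}\label{eq: max}
(dd^c\max(u,v))^n\geq{\bf 1}_{\{u\geq v\}}(dd^cu)^n+{\bf 1}_{\{u<v\}}(dd^cv)^n
\end{equation}
and the volume-capacity estimate \cite{ACKPZ09}: there are $C,\alpha>0$ such that
\begin{equation}\label{eq: vol}
\vol(K)\leq C\exp\big(-\alpha\,\capa(K,\Omega)^{-1/n}\big)
\end{equation}
for all Borel sets $K\subset\Omega$. If $\varphi$ is as in \eqref{eq: sub} and $\nu\leq(dd^c\varphi)^n$, we denote by $U_\nu$ the solution to \eqref{eq: Dir} with right-hand side $\nu$ and $g=0$. Then $\varphi\leq U_\nu\leq0$.

On a compact Hermitian manifold $(X,\omega)$ we write $\omega_u=\omega+dd^cu$. Every $\omega$-psh function is a decreasing limit of smooth ones \cite{Dem92}. The following replaces Lemma \ref{lem: CP}(b).

\begin{prop}\label{prop: dom}
Let $u,\phi$ be bounded $\omega$-psh functions such that $\omega_\phi^n\geq2\omega_u^n$ on $\{u<\phi\}$. Then $u\geq\phi$.
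\end{prop}

\begin{proof}
By \cite[Proposition 2.3]{LPT21} (see also \cite{Ng16}), if $v$ is a bounded $\omega$-psh function and $\omega_v^n\geq e^{\lambda(v-u)}\omega_u^n$ for some $\lambda>0$, then $v\leq u$. By \eqref{eq: max} this applies to $v=\max(u,\phi)$ with $\lambda$ small.
\end{proof}

\section{Continuity of solutions}\label{sect: suff}

\subsection{In strictly pseudoconvex domains}

The main estimate says that measures of small mass have uniformly small potentials.

\begin{prop}\label{prop: small}
Let $\varphi$ be as in \eqref{eq: sub}, with $\kappa_\varphi\leq\varpi$, and assume \eqref{eq: Dini}. For each $\e\in(0,1)$ there is $m_0>0$ such that
\[
\nu\leq(dd^c\varphi)^n\ \text{ and }\ \nu(\Omega)\leq m_0\quad\Longrightarrow\quad U_\nu\geq\e\varphi-2\e.
\]
\end{prop}

\begin{proof}
Write $w=U_\nu$. For $t\geq\e$ set
\[
K(t):=\{w<\e\varphi-t\},\qquad m(t):=\nu(K(t)).
\]
Since $w\geq\varphi$, these sets lie in the compact set $\{\varphi\leq-\e\}$. Fix a domain $\Omega'\Subset\Omega$ containing it. For $\delta$ small, the standard convolution $\varphi_\delta$ is psh on $\Omega'$ and satisfies
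\[
0\leq\varphi_\delta-\varphi\leq\varpi(\delta),\qquad (dd^c\varphi_\delta)^n\leq C\delta^{-2n}dV.
\]
Put $A:=4(2/\e)^{n-1}$. We claim that for $s\geq\varpi(\delta)$,
\begin{equation}\label{eq: key}
m(t+s+A\varpi(\delta))\leq\tfrac14m(t)+C\delta^{-2n}\vol(K(t+s)).
\end{equation}
Set $\chi:=(\varphi+\varphi_\delta)/2$ and consider the subsets of $\Omega'$
\[
V:=\{w+A\varphi_\delta<(\e+A)\varphi-t-s\},\qquad V':=\{w<\e\chi-t-s\}.
\]
They satisfy
\[
K(t+s+A\varpi(\delta))\subset V\subset K(t+s)\subset V'\subset K(t).
\]
Let $T:=\sum_{j=0}^{n-1}(dd^c\varphi)^j\wedge(dd^c\varphi_\delta)^{n-1-j}$, and note that $T\leq2^{n-1}(dd^c\chi)^{n-1}$. We apply Lemma \ref{lem: CP}(a) once on $V$, and then $n-1$ times on $V'$, each time replacing a factor $\e\,dd^c\chi$ by $dd^cw$. This gives
\begin{align*}
A\int_V\big((dd^c\varphi)^n-(dd^c\varphi_\delta)^n\big)&=A\int_V(dd^c\varphi-dd^c\varphi_\delta)\wedge T\leq\int_Vdd^cw\wedge T\\
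&\leq2^{n-1}\int_{V'}dd^cw\wedge(dd^c\chi)^{n-1}\\
&\leq(2/\e)^{n-1}\int_{V'}(dd^cw)^n\leq \frac A4\,m(t).
\end{align*}
As $\nu\leq(dd^c\varphi)^n$, this proves \eqref{eq: key}. Lemma \ref{lem: CP}(c) also gives
\begin{equation}\label{eq: cap}
s^n\capa(K(t+s),\Omega)\leq m(t).
\end{equation}

Now take $\delta_j:=\exp(-2^{j/(4n)})$ and $s_j:=2^{-j/(2n)}+\varpi(\delta_j)$. If $m(t)\leq2^{-j}$, then \eqref{eq: cap} and \eqref{eq: vol} yield
\[
\vol(K(t+s_j))\leq C\exp(-\alpha2^{j/(2n)}).
\]
For $j$ large, independently of $\nu$ and $t$, the last term of \eqref{eq: key} is thus at most $2^{-j-2}$. Hence
\[
m(t)\leq2^{-j}\quad\Longrightarrow\quad m(t+s_j+A\varpi(\delta_j))\leq2^{-j-1}.
\]
Condition \eqref{eq: Dini} is equivalent to $\sum_j\varpi(\delta_j)<\infty$. Choose $j_0$ so large that $\sum_{j\geq j_0}(s_j+A\varpi(\delta_j))<\e$, and set $m_0:=2^{-j_0}$. Iterating from $t=\e$, we find $t<2\e$ with $m(t)=0$. By \eqref{eq: cap} and \eqref{eq: vol}, $K(2\e)$ has zero volume. Thus $w\geq\e\varphi-2\e$ almost everywhere, hence everywhere.
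\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}, sufficiency]
Let $u$ solve \eqref{eq: Dir}, and let $u_\delta\searrow u$ be its convolutions, defined on $\Omega_\delta=\{{\rm dist}(\cdot,\partial\Omega)>\delta\}$. Fix $\e>0$. Since $u$ tends to $g$ at the boundary, for small $\delta$ the sets
\[
E_\delta:=\{z\in\Omega_\delta: u<u_\delta-\e\}
\]
lie in a fixed compact subset of $\Omega$. They decrease to the empty set, so $\mu(E_\delta)\to0$. By Proposition \ref{prop: small}, $w_\delta:=U_{{\bf 1}_{E_\delta}\mu}$ tends to $0$ uniformly.

The set $\{u<u_\delta-\e+w_\delta\}$ is contained in $E_\delta$, where $(dd^cu)^n\leq(dd^c(u_\delta+w_\delta))^n$. It is therefore empty, by Lemma \ref{lem: CP}(b). Hence $0\leq u_\delta-u\leq\e+\|w_\delta\|_\infty$. So $u_\delta\to u$ locally uniformly, and $u$ is continuous.
\end{proof}

\subsection{On Hermitian manifolds}

Assume \eqref{eq: Dini}, and let $\mu$ be a $\varpi$-dominated measure on $(X,\omega)$. We first construct the auxiliary potentials.

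\begin{lemma}\label{lem: aux}
Fix $M>0$. If $E\subset X$ is a Borel set with $\mu(E)$ small enough, there is an $\omega$-psh function $\rho$ with $|\rho|\leq1$ and $\omega_\rho^n\geq M{\bf 1}_E\,\mu$.
\end{lemma}

\begin{proof}
Choose concentric coordinate balls $B_l'\Subset B_l$, $1\leq l\leq k$, such that the $B_l'$ cover $X$ and $\mu\leq(dd^c\varphi_l)^n$ on $B_l$, where $\kappa_{\varphi_l}=O(\varpi)$. Subtract a constant from $\varphi_l$ and take the maximum with a large multiple of a defining function of $B_l$. We may then assume that $\varphi_l=0$ on $\partial B_l$, while keeping the domination on $B_l'$.

Fix $\e>0$. If $\mu(E)$ is small, Proposition \ref{prop: small} provides $w_l\in\PSH(B_l)$ with $-\e\leq w_l\leq0$ and $(dd^cw_l)^n={\bf 1}_{E\cap B_l'}\,\mu$. Take $\chi_l\in C^\infty(X,[-1,1])$ equal to $-1$ on $B'_l$ and to $1$ near $X\setminus B_l$, and $A\geq1$ with $dd^c\chi_l\geq-A\omega$. Then $\rho_l:=\max(w_l/\e,\chi_l)$, extended by $1$, is $A\omega$-psh. The function $\rho:=(Ak)^{-1}\sum_l\rho_l$ is $\omega$-psh, $|\rho|\leq 1$, and $\omega_\rho^n\geq(Ak\e)^{-n}{\bf 1}_E\,\mu$. It suffices to take $\e$ small.
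\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: compact}, part (1) and sufficiency in (2)]
Let $u$ be bounded with $\omega_u^n\leq\mu$. Take smooth $\omega$-psh functions $u_j\searrow u$ with $|u_j|\leq C$. Fix $\e\in(0,1)$ and set $E_j:=\{u<u_j-\e\}$. Since $\mu(E_j)\to0$, for $j$ large Lemma \ref{lem: aux} gives $\rho$ with $\e^n\omega_\rho^n\geq2\cdot{\bf 1}_{E_j}\mu$. The $\omega$-psh function
\[
\phi:=(1-\e)u_j+\e\rho-(C+2)\e
\]
satisfies $\phi\leq u_j-\e$. Hence $\omega_\phi^n\geq2\omega_u^n$ on $\{u<\phi\}\subset E_j$. Proposition \ref{prop: dom} gives $u\geq\phi\geq u_j-(2C+3)\e$. The convergence of $u_j$ is therefore uniform, which proves (1).

Now let $\omega$ be K\"ahler and $\mu(X)=\int_X\omega^n$. As $\mu$ vanishes on pluripolar sets, \cite{GZ07} provides a solution $u$ in the class $\mathcal E(X,\omega)$, in which the comparison principle holds. For $M$ large, Lemma \ref{lem: aux} gives $\rho$ with $\omega_\rho^n\geq2^n{\bf 1}_{\{u<-M\}}\mu$. Set $\phi:=\rho/2-M-1$. Then $\{u<\phi\}\subset\{u<-M\}$, so
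\[
\int_{\{u<\phi\}}(\mu+2^{-n}\omega^n)\leq\int_{\{u<\phi\}}\omega_\phi^n\leq\int_{\{u<\phi\}}\mu.
\]
Thus $u\geq\phi$ is bounded, and it is continuous by (1).
\end{proof}

\subsection{The case of Hessian equations}

We refer to \cite{CZ20} for $m$-subharmonic functions and their capacity $\capa_m$. Set $H_m(u):=(dd^cu)^m\wedge(dd^c|z|^2)^{n-m}$.

\begin{theorem}\label{thm: Hessian}
Let $1\leq m<n$ and let $\Omega$ be a smoothly bounded strictly $m$-pseudoconvex domain. Assume that $\mu\leq H_m(\varphi)$, where $\varphi\in C(\overline\Omega)$ is $m$-subharmonic, vanishes on $\partial\Omega$, and satisfies $\int_0^1\kappa_\varphi(t)\,dt/t<\infty$. Then for every $g\in C(\partial\Omega)$ there is an $m$-subharmonic $u\in C(\overline\Omega)$ with $H_m(u)=\mu$ and $u=g$ on $\partial\Omega$.
\end{theorem}

\begin{proof}
A bounded solution exists by \cite{Ng13}, and Lemma \ref{lem: CP} holds for $m$-subharmonic functions. So it is enough to prove the analogue of Proposition \ref{prop: small}. Inequalities \eqref{eq: key} and \eqref{eq: cap} hold with $m$ in place of $n$ and $\kappa_\varphi$ in place of $\varpi$, by the same proof. Instead of \eqref{eq: vol} we have $\vol\leq C\,\capa_m^{\,p}$ for some $p>1$, by \cite{DK14}. Take $\delta_j=2^{-\sigma j}$ and $s_j=\delta_j+\kappa_\varphi(\delta_j)$. The last term of \eqref{eq: key} is then at most $C2^{2m\sigma j-p(1-m\sigma)j}$. This is below $2^{-j-2}$ if $\sigma>0$ is small and $j$ is large. Since $\sum_j\kappa_\varphi(\delta_j)<\infty$, we conclude as before.
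\end{proof}

\section{Necessity of the Dini condition}\label{sect: nec}

In this section $\D_r\subset\C$ and $\B_r\subset\C^{n-1}$ are the disc and the ball of radius $r$ centered at $0$, and $\D=\D_1$, $\B=\B_1$. We set
\[
\tau(\zeta):=-\log(1-|\zeta|^2),\qquad D_R:=\{\tau<R\}\subset\D,
\]
so that $\tau_{\zeta\bar\zeta}=(1-|\zeta|^2)^{-2}$. The mean of $f$ on the circle $|\zeta|=r$ is denoted by $\mean{f}_r$. Constants implicit in $O(\cdot)$ are absolute, and so are $C_0$ and $C_1$ below.

\subsection{Two families of holomorphic discs}

We begin with a potential which is reproduced, at a smaller scale, by self-maps of the disc.

\begin{lemma}\label{lem: model}
There is a smooth subharmonic function $G$ on $\D$ with
\begin{equation}\label{eq: G}
|G-\tau|\leq C_0,\qquad |G_\zeta|^2\leq C_0\tau_{\zeta\bar\zeta},\qquad G_{\zeta\bar\zeta}\leq C_0\tau_{\zeta\bar\zeta},
\end{equation}
and, for each integer $s\geq1$, a holomorphic map $\phi_s:\D\to\D$ fixing $0$ such that $H_s:=G\circ\phi_s-s^{-2}G$ is harmonic. Moreover, if $\theta:\D\to\D$ is holomorphic, $\theta(0)=0$ and $\varrho\geq1$, then
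\begin{equation}\label{eq: deviation}
\mean{e^{\tau\circ\theta}}_r\leq4e^{s^2\varrho}\quad\Longrightarrow\quad\mean{(\tau\circ\phi_s\circ\theta-\varrho)^+}_r\leq C_0\sqrt\varrho.
\end{equation}
\end{lemma}

\begin{proof}
Take a regular hyperbolic quadrilateral in $\D$ with angles $\pi/4$ and a vertex at $0$. Map it conformally onto the unit square, sending vertices to vertices and $0$ to $0$. By Schwarz reflection this map extends to a branched covering $h:\D\to\C$. Its local degree is $2$ at all points over $\mathbb Z[i]$, and $1$ elsewhere. Since $s\mathbb Z[i]\subset\mathbb Z[i]$, the map $h/s$ also has local degree $2$ at all points over $\mathbb Z[i]$. By the monodromy theorem it lifts through $h$: there is $\phi_s$ with $h\circ\phi_s=h/s$ and $\phi_s(0)=0$.

The area forms $dd^c|h|^2$ and $dd^c\tau$ are invariant under the reflection group. They therefore descend to a compact Riemann surface $\D/\Gamma$, with $\Gamma$ a torsion-free Fuchsian subgroup of finite index. Hence $c\,dd^c|h|^2=dd^c(\tau+\chi)$ for some $c>0$ and some smooth $\Gamma$-invariant $\chi$ with $\chi(0)=0$. The function $G:=\tau+\chi$ satisfies \eqref{eq: G}, and $H_s$ is harmonic with $H_s(0)=0$.

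To prove \eqref{eq: deviation}, note that
\begin{equation}\label{eq: tauphi}
\tau\circ\phi_s=s^{-2}\tau+H_s+O(1).
\end{equation}
The hypothesis gives $\mean{(\tau\circ\theta-s^2\varrho)^+}_r\leq4$. Since $\mean{H_s\circ\theta}_r=0$, it follows that $\mean{\tau\circ\phi_s\circ\theta}_r=O(\varrho)$. By the gradient bound in \eqref{eq: G}, the function $4C_0(\tau\circ\phi_s+s^{-4}\tau)-H_s^2$ is subharmonic, and it vanishes at $0$. Hence $\mean{H_s^2\circ\theta}_r=O(\varrho)$. Now \eqref{eq: deviation} follows from \eqref{eq: tauphi} and the Cauchy-Schwarz inequality, after enlarging $C_0$.
\end{proof}

For $0\leq b<1$ let $\sigma_b(x):=(x+b)/(1+bx)$. Then
\begin{equation}\label{eq: Mob}
\tau(\sigma_b(x))=\tau(x)+\tau(b)+\log|1+bx|^2.
\end{equation}
For a holomorphic map $f:\D\to\D$ we write $f^\#:=(1-|\zeta|^2)|f'|/(1-|f|^2)$.

\begin{lemma}\label{lem: Schur}
Fix $0<\beta\leq1/4$. Set $f_0=0$ and $f_{k+1}(\zeta)=\zeta\,\sigma_\beta(f_k(\zeta^2))$. Then $\tau\circ f_k\leq k$ and $|f_k'|\leq4^k$ on $\overline\D$, and
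\[
\mean{\tau\circ f_k}_1=k\tau(\beta),\qquad\mean{e^{\tau\circ f_k}}_1\leq e^{3k\beta^2},\qquad f_k^\#=O(\beta).
\]
\end{lemma}

\begin{proof}
The two pointwise bounds follow by induction, using \eqref{eq: Mob} and $|\sigma_\beta'|\leq5/3$. The mean of $\log|1+\beta f_k|^2$ is zero, so \eqref{eq: Mob} gives the first mean value. As $f_k$ is odd, $\mean{e^{\tau\circ f_k}f_k}_1=0$. Therefore
\[
\mean{e^{\tau\circ f_{k+1}}}_1\leq\frac{1+\beta^2}{1-\beta^2}\mean{e^{\tau\circ f_k}}_1\leq e^{3\beta^2}\mean{e^{\tau\circ f_k}}_1.
\]

For the last bound, put $x:=\sigma_\beta(f_k(\zeta^2))$. The Schwarz-Pick lemma gives
\begin{equation}\label{eq: rec}
f_{k+1}^\#(\zeta)\leq(1-|\zeta|^2)\frac{|x|}{1-|x|^2}+|\zeta|f_k^\#(\zeta^2).
\end{equation}
Let $l\geq0$ be the least integer with $|\zeta|^{2^l}\leq1/2$, so that $1-|\zeta|^2=O(2^{-l})$. By induction, $|f_k|\leq\beta$ on $\overline\D_{1/2}$. Each application of $\sigma_\beta$ increases ${\rm artanh}|\cdot|$ by at most ${\rm artanh}\,\beta$. Hence ${\rm artanh}|x|\leq(l+2)\,{\rm artanh}\,\beta$. Since $e^{2\,{\rm artanh}\,\beta}\leq5/3$, the first term on the right of \eqref{eq: rec} is $O(\beta(l+2)(5/6)^l)$. For $l=0$ this gives $f_k^\#=O(\beta)$ on $\overline\D_{1/2}$. For $l\geq1$, squaring $\zeta$ lowers $l$ by one, and we sum the convergent series.
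\end{proof}

We now attach copies of $f_N$ along the circle $|\zeta|=b$.

\begin{lemma}\label{lem: attach}
Let $N\geq C_1$ be an integer, $e^{-N}\leq\beta\leq1/4$, and $0<b<1$ with $\tau(b)\leq2N$. There are a holomorphic map $\theta:\D\to\D$ with $\theta(0)=0$, and radii
\[
1-e^{-5N}\leq r_0<r_0'<r_1<r_1'<\dots<r_{2N}\leq1-e^{-17N},
\]
with the following properties. For $0\leq k<2N$ let $A_k:=\{r_k<|\zeta|<r_{k+1}\}$, and let $e_k$ be the function vanishing on $\partial A_k$ such that $G\circ\theta+e_k$ is harmonic on $A_k$. Then
\begin{enumerate}
\item[(i)] $|\theta(\zeta)-b\zeta|\leq2\exp(-e^N)$ for $|\zeta|\leq r_0$;
\item[(ii)] $\mean{e^{\tau\circ\theta}}_r\leq4e^{\tau(b)+3N\beta^2}$ for all $r<1$;
\item[(iii)] $0\leq e_k\leq C_1\beta^2$, and $\sum_k\mean{e_k}_{r_k'}\geq\frac12N\beta^2-C_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set
\[
\theta(\zeta):=\zeta\,\sigma_b(f_N(\zeta^M)),\qquad M:=\lceil e^{7N}\rceil.
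\]
Since $|f_N(\zeta^M)|\leq|\zeta|^M$, the inequality in (i) holds whenever $1-|\zeta|\geq e^{-6N}$. Property (ii) follows from \eqref{eq: Mob}, Lemma \ref{lem: Schur} and the subharmonicity of $e^{\tau\circ\theta}$. These also give, for $N$ large,
\[
\mean{\tau\circ\theta}_1=\tau(b)+N\tau(\beta),\qquad\tau(\sigma_b(f_N))\leq4N,\qquad|\theta'|\leq e^{10N}.
\]
In particular $\tau\circ\theta$ is $e^{15N}$-Lipschitz on $\overline\D$. As in \eqref{eq: rec},
\begin{equation}\label{eq: Bloch}
\theta^\#\leq2e^{-5N}e^{4N}+O(\beta)=O(\beta)\quad\text{when }1-|\zeta|\leq e^{-5N}.
\end{equation}

Let $x_i:=-4^{-i}e^{-5N}$ and $m_i:=\mean{G\circ\theta}_{\exp x_i}$. The sequence $(m_i)$ is nondecreasing. By the estimates above and \eqref{eq: G},
\[
m_i=\tau(b)+O(1)\ \text{ for }0\leq i\leq3,\qquad m_i=\tau(b)+N\tau(\beta)+O(1)\ \text{ for }i\geq8N.
\]
Choose $j\in\{0,1,2,3\}$ such that
\[
\sum_{k\geq0}(m_{4k+j+1}-m_{4k+j})\leq\tfrac14N\tau(\beta)+O(1).
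\]
Set $r_k:=\exp x_{4k+j}$ and $r_k':=\exp x_{4k+j+1}$. These radii lie in the stated range, and $1-r_0\geq e^{-6N}$, which gives (i).

The circular mean of a harmonic function is affine in $\log r$. With $i=4k+j$ we have $(x_{i+4}-x_{i+1})/(x_{i+4}-x_i)\leq1/4$, so
\[
\mean{e_k}_{r_k'}\geq\tfrac34(m_{i+4}-m_i)-(m_{i+1}-m_i).
\]
Summing over $k$, and using $\tau(\beta)\geq\beta^2$, we get the lower bound in (iii). Finally, $e_k\geq0$ because $G\circ\theta$ is subharmonic. By \eqref{eq: G} and \eqref{eq: Bloch}, $e_k+c\beta^2\tau$ is subharmonic on $A_k$ for some absolute $c$. The oscillation of $\tau$ on $A_k$ is at most $\log256$, so $e_k=O(\beta^2)$.
\end{proof}

\subsection{The inductive step}

We use coordinates $(z,w)\in\D\times\B$ and regard $G$ and $\tau$ as functions of $z$. For a continuous psh function $\Psi$ on $\D\times\B$, $R>0$ and $0<t<1$, we define
\[
\gamma(\Psi;R,t):=\inf_v\,(-v(0)).
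\]
The infimum is over all bounded psh functions $v\leq0$ on $D_R\times\B_t$ with $(dd^cv)^n\geq(dd^c\Psi)^n$. The quantity $\gamma$ is nonnegative, and nondecreasing in $R$ and $t$. The next result increases it by about $N\eta$, at the cost of a perturbation of size only $\eta$.

\begin{prop}\label{prop: step}
There is an absolute constant $C\geq8$ with the following property. Let $N\geq C$ and $s\geq1$ be integers, and let $a,\eta,R>0$ satisfy
\[
a':=s^2a\leq1,\qquad e^{-N}\leq\eta\leq a/C,\qquad R\leq N.
\]
Set $t:=\exp(-e^N)$ and $E:=\exp(e^{CN})$, and define $R'$ by
\begin{equation}\label{eq: time}
a'R'=aR+C(N\eta+a').
\end{equation}
Let $\psi\in C(\D\times\B)$ be such that $|\psi|\leq\eta/C$ and $aG+\psi$ is psh. Then there is $\psi'\in C(\D\times\B)$ with $-\eta\leq\psi'\leq0$, such that $a'G+\psi'$ is psh, $\psi'$ is psh on $\{\|w\|>t\}$, and
\begin{gather}
\kappa_{\psi'}(r)\leq Er+\kappa_\psi(Er),\label{eq: mod}\\
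\gamma(a'G+\psi';R',t)\geq\Big(1-\frac\eta a\Big)\gamma(aG+\psi;R,1/E)+\frac{N\eta}C-Ca'\sqrt{R'}.\label{eq: gain}
\end{gather}
\end{prop}

\begin{proof}
We shall fix absolute constants $L$, $q$ and $C$, in this order, each large compared with the previous ones. Set $\delta:=\eta/q$, so that $|\psi|\leq\delta$. Apply Lemma \ref{lem: attach} with
\[
\beta^2=\frac{\eta}{2C_1a},\qquad\tau(b)=R+2L+1.
\]
Put $\Theta:=\phi_s\circ\theta$ and
\[
\mathcal G:=a'G\circ\Theta=aG\circ\theta+\mathcal H,\qquad\mathcal H:=a'H_s\circ\theta.
\]
The function $\mathcal H$ is harmonic. So is $\ell_k:=\mathcal G+ae_k$ on $A_k$, and $0\leq\ell_k-\mathcal G\leq\eta/2$.

\medskip
\emph{Step 1: a tube around a disc.} Let $p$ be the Taylor polynomial of $\Theta$ of degree $\lceil e^{19N}\rceil$. Its coefficients are bounded by $1$, and $|p-\Theta|\leq t/4$ on $\overline\D_{r_{2N}}$. The formulas
\[
\zeta=2w_1/t,\qquad\xi=(z-p(\zeta),w_2,\dots,w_{n-1})
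\]
define a polynomial automorphism of $\C^n$ fixing $0$. On $\D\times\B$, the norm and the Lipschitz constant of $(\zeta,\xi)$ are less than $B:=\exp(e^{21N})$. Consider the tube
\[
Q:=\{|\zeta|\leq r_{2N},\ \|\xi\|\leq t/4\}.
\]
On $Q$ we have $|z-\Theta(\zeta)|\leq t/2$ and $|\Theta(\zeta)|\leq1-e^{-17N}$. Hence $Q\subset\D\times\B_t$, and \eqref{eq: G} gives
\begin{equation}\label{eq: tube}
|a'G(z)-\mathcal G(\zeta)|\leq\delta,\qquad|\tau(z)-\tau(\Theta(\zeta))|\leq1\quad\text{on }Q.
\end{equation}
We measure the distance to the disc $\{\xi=0\}$ by
\[
y:=\frac{\log(\|\xi\|/B)}{\log(4B/t)}.
\]
This function is psh and negative on $\D\times\B$, and equals $-1$ where $\|\xi\|=t/4$. Set $y_k:=-q^{2N-k}$ for $0\leq k\leq2N$. The set $\{y\leq y_0\}$ has the form $\{\|\xi\|\leq\rho_0\}$, with $\log(1/\rho_0)=e^{O(N)}$. In particular $\rho_0>1/E$.

\medskip
\emph{Step 2: construction of $\psi'$.} We start from the psh function
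\[
\Phi:=a'G(z)+\max(-\eta,\delta y).
\]
It equals $a'G-\delta$ on $\{y=-1\}$, and $a'G-\eta$ on $\{y\leq-q\}$. On $Q_k:=Q\cap\{\zeta\in\overline{A_k}\}$, $0\leq k<2N$, consider the psh function
\[
\Phi_k:=\ell_k(\zeta)-\eta-2\delta+\delta\frac{y}{|y_{k+1}|}.
\]
By \eqref{eq: tube}, $\Phi_k\leq a'G-\eta/2-\delta$ on $Q_k$, and $\Phi_k\leq a'G-\eta-\delta$ where $\zeta\in\partial A_k$. Hence $\Phi_k<\Phi$ on $\partial Q_k$. Also $\Phi_k<\Phi$ where $y\leq y_k$.

Next we insert $\psi$ in the inner part of the tube. Let $Q_*:=Q\cap\{\tau(b\zeta)\leq R+2L\}$. On $Q_*$ we have $1-|\zeta|^2\geq e^{-2N}$, so $|\zeta|<r_0$. The function $\tau_R(x):=-\log(1-(1-e^{-R})|x|^2)$ is subharmonic on $\D$, and $\tau_R=\min(\tau,R)+O(1)$. Define the psh function
\[
\Phi_*:=\Big(1-\frac\delta a\Big)(aG+\psi)(b\zeta,\xi)+\delta\,\tau_R(b\zeta)+\mathcal H(\zeta)+L\delta-\eta\quad\text{on }Q_*.
\]
By Lemma \ref{lem: attach}(i) and \eqref{eq: tube}, $|aG(b\zeta)+\mathcal H(\zeta)-a'G(z)|\leq2\delta$ on $Q_*$. Therefore
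\[
\Big|\frac{\Phi_*-(a'G(z)-\eta)}{\delta}-L+(\tau(b\zeta)-R)^+\Big|\leq C_0+4.
\]
Take $L:=C_0+5$ and $q>2L+1$. Then $\Phi_*<a'G-\delta$ on $Q_*$, and $\Phi_*<\Phi$ on $\partial Q_*$. Moreover
\begin{equation}\label{eq: core}
\Phi_*>\Phi\quad\text{on }\{\tau(b\zeta)\leq R,\ y\leq y_0\}.
\end{equation}

Let $\Psi'$ be equal to $\max(\Phi,\Phi_k)$ on each $Q_k$, to $\max(\Phi,\Phi_*)$ on $Q_*$, and to $\Phi$ elsewhere. These sets have disjoint interiors, so $\Psi'$ is continuous and psh. The function $\psi':=\Psi'-a'G$ takes values in $[-\eta,0]$. It equals the psh function $\max(-\eta,\delta y)$ outside $Q$. With $\Omega_k:=\{\zeta\in A_k,\ y<y_{k+1}\}$ we also have
\begin{align}
\Psi'&\geq\ell_k-\eta-3\delta&&\text{on }\partial\Omega_k,\label{eq: outer}\\
\Psi'&=a'G-\eta\leq\mathcal G-\eta+\delta&&\text{on }\{\zeta\in A_k,\ y\leq y_k\}.\label{eq: inner}
\end{align}
For \eqref{eq: outer}, use $\Psi'\geq\Phi$ where $\zeta\in\partial A_k$, and $\Psi'\geq\Phi_k$ where $y=y_{k+1}$.

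\medskip
\emph{Step 3: the modulus of continuity.} Replacing $y$ by $\max(y,y_0)$ in the formulas does not change $\Psi'$. This truncation is Lipschitz with constant at most $B/\rho_0$. By \eqref{eq: G} and the Schwarz-Pick lemma, the gradients of $G(z)$, $G(b\zeta)$, $\tau_R(b\zeta)$, $\mathcal H$ and $\mathcal G$ with respect to their own variables are $e^{O(N)}$ on $Q$, and so is $\Delta\mathcal G$. The same holds for $\nabla\ell_k$. Indeed, a radial barrier bounds $\nabla(\ell_k-\mathcal G)$ on $\partial A_k$, and $|\nabla\ell_k|$ is subharmonic.

Thus each function entering the definition of $\psi'$ has Lipschitz constant $\exp(e^{O(N)})$, apart from the term $(1-\delta/a)\psi(b\zeta,\xi)$ on $Q_*$. To estimate $\psi'(x)-\psi'(x')$ from above, follow the function which realizes the maximum at $x$ along the segment $[x,x']$. If the segment leaves its domain, continue from the first exit point with $\Phi-a'G$, which is larger there. This gives \eqref{eq: mod}.

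\medskip
\emph{Step 4: the estimate of $\gamma$.} Let $v$ be a competitor for $\gamma(\Psi';R',t)$. The tube need not lie in $D_{R'}\times\B_t$, so we first extend $v$. Since $|\Psi'-a'\tau|\leq(C_0+1)a'$, the function $\Psi'-a'(R'-C_0-2)$ is nonnegative where $\tau\geq R'-1$. Hence
\[
\tilde v:=\max\big(v,\ \Psi'-a'(R'-C_0-2)\big)
\]
extends, by its second entry, to a locally bounded psh function on $\D\times\B_t$. By \eqref{eq: max} it satisfies $(dd^c\tilde v)^n\geq(dd^c\Psi')^n$. Also $\tilde v\leq a'((\tau-R')^++O(1))$.

The functions $v_k(\zeta):=\max_{y\leq y_k}\tilde v(\zeta,\xi)$ are subharmonic near $\overline\D_{r_{2N}}$. Set $V_k:=\mean{v_k}_{r_k}$. We compare $v(0)$ with $V_0$, then $V_k$ with $V_{k+1}$, and finally we bound $V_{2N}$.

Let $P$ be harmonic on $\D_{r_0}$ and continuous up to the boundary, with $P\geq v_0$. By \eqref{eq: core}, $\Psi'=\Phi_*$ on $\{b\zeta\in D_R,\ \|\xi\|<1/E\}$. Thus, in the coordinates $(b\zeta,\xi)$, the function $(\tilde v-P)/(1-\delta/a)$ is a competitor for $\gamma(aG+\psi;R,1/E)$. The infimum of $P(0)$ over all such $P$ is $V_0$, so
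\begin{equation}\label{eq: first}
v(0)\leq\tilde v(0)\leq V_0-(1-\eta/a)\,\gamma(aG+\psi;R,1/E).
\end{equation}

Next let $P\geq v_{k+1}$ be a harmonic majorant of the same kind on $\D_{r_{k+1}}$. By \eqref{eq: outer},
\[
\tilde v-P\leq0\leq\Psi'-\ell_k+\eta+3\delta\quad\text{on }\partial\Omega_k.
\]
As $P$ and $\ell_k$ are pluriharmonic, Lemma \ref{lem: CP}(b) gives $\tilde v-P\leq\Psi'-\ell_k+\eta+3\delta$ in $\Omega_k$. With \eqref{eq: inner} we obtain $v_k\leq P-ae_k+4\delta$ on $A_k$. We average over $|\zeta|=r_k'$, use $V_k\leq\mean{v_k}_{r_k'}$, and take the infimum over $P$. This gives
\[
V_k\leq V_{k+1}-a\mean{e_k}_{r_k'}+4\delta.
\]
Summing over $k$, we deduce from Lemma \ref{lem: attach}(iii) that, for $q\geq64C_1$,
\begin{equation}\label{eq: second}
V_0\leq V_{2N}-\frac{N\eta}{4C_1}+C_1a+8N\delta\leq V_{2N}-\frac{N\eta}{8C_1}+C_1a'.
\end{equation}

Finally, \eqref{eq: time} ensures that $R'\geq1$ and $s^2R'\geq\tau(b)+3N\beta^2$. By Lemma \ref{lem: attach}(ii) we can apply \eqref{eq: deviation} with $\varrho=R'$. Using \eqref{eq: tube} we get
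\[
V_{2N}\leq a'\mean{(\tau\circ\Theta-R')^+}_{r_{2N}}+O(a')=O(a'\sqrt{R'}).
\]
Together with \eqref{eq: first} and \eqref{eq: second}, this proves \eqref{eq: gain}.
\end{proof}

\subsection{Discontinuous solutions}

We now iterate Proposition \ref{prop: step}, starting from the finest scale.

\begin{prop}\label{prop: iterate}
There is an absolute constant $R_*$ with the following property. Let $\varpi$ be a modulus for which \eqref{eq: Dini} fails, and let $0<t<1$. Then there is $\psi\in C(\D\times\B)$ with $|\psi|\leq t$ and $\kappa_\psi\leq\varpi$, such that $G+\psi$ is psh, $\psi$ is psh on $\{\|w\|>t\}$, and $\gamma(G+\psi;R_*,t)\geq1$.
\end{prop}

\begin{proof}
It suffices to obtain $\kappa_\psi\leq2\varpi$. Let $C$ be the constant of Proposition \ref{prop: step}, and put $E(N):=\exp(e^{CN})$. We first find integers $N_j\geq8^j$ and numbers $\eta_j$, $j\geq1$, such that
\begin{gather*}
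N_{j+1}\geq CN_j,\qquad\eta_{j+1}\leq\eta_j/C,\qquad e^{-N_j}\leq\eta_j\leq1/N_j,\\
\eta_j\leq\varpi(E(N_j)^{-4}),\qquad\sum_jN_j\eta_j=+\infty.
\end{gather*}
Fix an integer $\Lambda\geq2C$. For $k\geq1$ set
\[
\hat\eta_k:=\min\big(\Lambda^{-k},\varpi(E(\Lambda^k)^{-4})\big),\qquad T_k:=\Lambda^k\hat\eta_k\leq1.
\]
The failure of \eqref{eq: Dini} means that $\sum_N\varpi(E(N)^{-4})=\infty$. By condensation, $\sum_kT_k=\infty$. Keep only the indices $k$ with $\hat\eta_{k+1}\leq\hat\eta_k/C$. At a discarded index $T_{k+1}\geq2T_k$. Each run of discarded indices is therefore finite, and its sum is at most the next term, which is kept. So the sum still diverges. We also discard the indices with $\hat\eta_k<\exp(-\Lambda^k)$, whose contribution is finite. Renumbering the remaining pairs $(\Lambda^k,\hat\eta_k)$ gives $(N_j,\eta_j)$.

Let $S\geq4$ be a large absolute constant, to be fixed below. Take $j_0$ large, and $j_1\geq j_0$ such that
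\[
S\leq\sum_{j=j_0}^{j_1}N_j\eta_j\leq S+1.
\]
Set $a_j:=4^{-j}$, $E_j:=E(N_j)$, $\psi_{j_1+1}:=0$ and $R_{j_1}:=1$. For $j=j_1,j_1-1,\dots,j_0$ we apply Proposition \ref{prop: step} to
\[
(N,a,\eta,R,\psi)=(N_j,a_j,\eta_j,R_j,\psi_{j+1}),
\]
and call the results $\psi_j$ and $R_{j-1}$. We take $s=2$ if $j>j_0$, so that $a'=a_{j-1}$. At the last step we take $s=2^{j_0}$, so that $a'=1$.

By \eqref{eq: time}, $a'R'\leq1+C(S+3)\leq2CS$ at every step. Hence $R_j\leq2CS4^j\leq N_j$, and all the hypotheses hold if $j_0$ is large. We may also assume that $\prod_{j\geq j_0}(1-\eta_j/a_j)\geq1/2$, $\eta_{j_0}\leq t$ and $\exp(-e^{N_{j_0}})\leq t$.

Let $\psi:=\psi_{j_0}$ and $R_*:=2CS$. Since $\exp(-e^{N_{j+1}})\leq1/E_j$, the inequalities \eqref{eq: gain} can be chained. The sum of the numbers $\sqrt{a'}$ over all steps is at most $2$, so
\[
\gamma(G+\psi;R_*,t)\geq\frac S{2C}-2C\sqrt{2CS}.
\]
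We fix $S$ so that the right-hand side is at least $1$.

It remains to estimate $\kappa_\psi$. As $E_{j+1}\geq E_j^2$, iterating \eqref{eq: mod} gives
\[
\kappa_\psi(r)\leq E_i^3r+\eta_{i+1}\ \ (j_0\leq i<j_1),\qquad\kappa_\psi(r)\leq E_{j_1}^3r.
\]
If $r>E_{j_0}^{-4}$, then $\kappa_\psi(r)\leq\eta_{j_0}\leq\varpi(r)$. Otherwise let $i\leq j_1$ be the largest index with $r\leq E_i^{-4}$. By concavity, $\varpi(r)\geq\eta_iE_i^4r\geq E_i^3r$. If $i<j_1$ we also have $\eta_{i+1}\leq\varpi(E_{i+1}^{-4})\leq\varpi(r)$. Hence $\kappa_\psi\leq2\varpi$.
\end{proof}

Both necessity statements follow from the next result.

\begin{theorem}\label{thm: local}
Let $n\geq2$ and let $\varpi$ be a modulus for which \eqref{eq: Dini} fails. There exist a domain $U=\D_r\times\B_{1/2}$, a psh function $\Phi$ on $U$ with $\kappa_\Phi=O(\varpi)$, a compact set $F\subset U$ of positive volume, and a decreasing sequence of open sets $W_I\Subset U$ with $\int_{W_I}(dd^c\Phi)^n\to0$, such that the following holds. If $v\leq0$ is continuous and psh on $U$, and $(dd^cv)^n\geq(dd^c\Phi)^n$ on some $W_I$, then $v\leq-1$ on $F$.
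\end{theorem}

\begin{proof}
Write $D_{R_*}=\D_{1-4\e}$ and take $r=1-2\e$. Let $F_0\subset\B_{1/4}$ be a compact set with empty interior and positive volume, and set $F:=\overline\D_\e\times F_0$. Choose points $p_i=(z_i,w_i)\in\overline\D_\e\times(\B_{1/4}\setminus F_0)$, $i\geq1$, with distinct $w_i$, whose set of accumulation points is $F$. Each $w_i$ is isolated in the sequence. So we can choose $t_i\leq2^{-i-4}$ such that the closed balls $w_i+\overline\B_{t_i}$ are pairwise disjoint.

Let $\psi_i$ be given by Proposition \ref{prop: iterate} for the modulus $2^{-i}\varpi$ and the radius $t_i$. With $A:=\sup_{\D_{1-\e}}G_{z\bar z}$, set
\[
\Phi(x):=A|z|^2+\sum_i\psi_i(x-p_i),\qquad x=(z,w)\in U.
\]
The series converges uniformly, and $\kappa_\Phi=O(\varpi)$. The $i$-th term is psh outside the set $\{\|w-w_i\|\leq t_i\}$, and it is psh everywhere after adding $A|z|^2$. These sets are disjoint, so the partial sums are psh, and so is $\Phi$. For the same reason, $\Phi-(G+\psi_i)(\cdot-p_i)$ is psh on the tube $Z_i:=p_i+D_{R_*}\times\B_{t_i}$.

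Set $W_I:=\bigcup_{i\geq I}Z_i$. The tubes are disjoint and lie in a compact subset of $U$, so the mass of $W_I$ tends to zero. If $v$ is as in the statement and $i\geq I$, then $v(\cdot+p_i)$ is a competitor for $\gamma(G+\psi_i;R_*,t_i)$. Hence $v(p_i)\leq-1$. By continuity, $v\leq-1$ on $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}, necessity]
After a translation and a dilation we may assume that $U\Subset\Omega$. Let $\mathcal N$ be a norm on $\C^n$ minus a constant, negative on $\overline{W_1}$ and positive on $\partial U$. For $A$ large, $\max(\Phi,A\mathcal N)$ extends by $A\mathcal N$ to a psh function $\Phi'$ on $\C^n$, equal to $\Phi$ on $W_1$. Let $\rho$ be a smooth psh defining function of $\Omega$, and set
\[
\varphi:=\max(\Phi'-A',A''\rho),
\]
with $A'>\sup_\Omega\Phi'$ and $A''$ large. Then $\varphi=0$ on $\partial\Omega$, $\varphi=\Phi-A'$ on $W_1$, and $\kappa_\varphi=O(\varpi)$.

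Let $\mu:={\bf 1}_{W_I}(dd^c\Phi)^n$ and $u:=U_\mu$. If $u$ is continuous, then $u\leq-1$ on $F$ by Theorem \ref{thm: local}. Lemma \ref{lem: CP}(c) then gives $\capa(F,\Omega)\leq2^n\mu(\Omega)$. This is false for $I$ large, since $F$ has positive volume. So $u$ is discontinuous. Multiplying $\varphi$ and $u$ by a small constant, we also get $\kappa_\varphi\leq\varpi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: compact}, necessity in (2)]
Identify $U$ with a relatively compact subset of a coordinate ball of $X$, and let $g\leq0$ be a bounded smooth potential of $\omega$ on $U$. The integrals $\int_X(-u)\,\omega^n$ are uniformly bounded for $\omega$-psh functions $u$ with $\sup_Xu=0$. Hence there is $\lambda>0$ such that no such function satisfies $g+u\leq-\lambda$ on $F$. For $I$ large we can choose $c>0$ so that
\[
\mu:=\lambda^n{\bf 1}_{W_I}(dd^c\Phi)^n+c\,\omega^n
\]
has mass $\int_X\omega^n$. This measure is $\varpi$-dominated. Suppose that $\omega_u^n=\mu$ with $u$ continuous and $\sup_Xu=0$. Theorem \ref{thm: local} applied to $(g+u)/\lambda$ gives $g+u\leq-\lambda$ on $F$, a contradiction.
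\end{proof}

\end{document}
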